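\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\name}[1]{{\sc #1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\title{Teardrops and the Uniformization of Fano Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complex Fano orbifold is the quotient of a manifold by a finite group if and only if it contains no teardrop, that is, no rational curve with exactly one orbifold point. This allows us to solve the Campana--Peternell problem for isolated quotient singularities by reducing it to the smooth case: a Fano orbifold with isolated orbifold points and nef tangent bundle is a finite quotient of a weighted projective space or of a Fano manifold with nef tangent bundle.
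\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By an orbifold we mean a connected, smooth and proper \name{Deligne--Mumford} stack $\X$ over $\CC$ with trivial generic stabilizer and projective coarse space $X$. It is Fano if $-K_\X$ is ample. A rational curve in $\X$ is a non-constant morphism $\PP^1\to\X$. A teardrop is a representable morphism $\PP(1,m)\to\X$ with $m\geq2$. Neither needs to be an embedding. Weighted projective spaces are always regarded as stacks, so that $\PP(1,m)$ is a projective line with one orbifold point of order $m$.

The simplest orbifolds are the quotients $[Z/\Gamma]$ of a manifold by a finite group. They contain no teardrops: since $\PP(1,m)$ is simply connected, a teardrop would lift to $Z$ and could not be representable. In dimension one, the converse follows from the classical uniformization of orbifold curves, see \cite{BN06}. There is a similar criterion for real 3-orbifolds, which rests on geometrization \cite{KL14}.

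It is natural to ask whether teardrops remain the only obstruction to uniformization for Fano orbifolds of higher dimension. They do:

\begin{thm}\label{mainthm}
Let $\X$ be an orbifold. Assume that $\X$ is Fano, or that any two points of $X$ are joined by a connected chain of rational curves in $\X$. Then exactly one of the following holds:
\begin{itemize}
\item $\X\cong[Z/\Gamma]$, where $Z$ is a projective manifold and $\Gamma$ a finite group;
\item $\X$ contains a teardrop.
\end{itemize}
\end{thm}

Our application concerns the problem of \name{Campana} and \name{Peternell} \cite{CP91}, which is to classify Fano varieties with nef tangent bundle. For manifolds they conjectured that only rational homogeneous spaces occur. A proof is given in a recent preprint of \name{Jiang} and \name{Li} \cite[cor.~37.2]{JL26}. Less is known in the singular case. \name{Iwai}, \name{Matsumura} and \name{Zhong} \cite{IMZ23} describe the maximal rationally connected fibrations of klt varieties with positive tangent sheaf. \name{Li} and \name{Zhou} \cite{LZ25} show that an orbifold with \emph{ample} tangent bundle is a finite quotient of a weighted projective space. We treat the nef case for isolated quotient singularities, in any dimension and for any Picard number. Here $T_\X$ is called nef if its pull-back to every smooth projective curve is nef.

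\begin{thm}\label{cpthm}
Let $\X$ be a Fano orbifold of dimension at least two in which only finitely many points have non-trivial stabilizer. Then $T_\X$ is nef if and only if $\X\cong[Z/\Gamma]$, where $\Gamma$ is finite and $Z$ is one of the following:
\begin{itemize}
\item a weighted projective space with pairwise coprime weights;
\item a Fano manifold with nef tangent bundle.
\end{itemize}
\end{thm}

The proof does not depend on the theorem of \name{Jiang} and \name{Li}, which identifies the manifolds in the second case as the spaces $G/P$. If the orbifold points are not isolated, theorem~\ref{mainthm} still reduces the case without teardrops to that of manifolds. We do not classify the remaining case, and example~\ref{conic} shows that the list becomes longer there.

Rational curves alone do not exhibit the cover in theorem~\ref{mainthm} as a manifold, and the decisive step is analytic. Assuming that there are no teardrops, we construct a finite \'etale cover on which certain families of rational curves have no monodromy. If this cover had an orbifold point, we would take a small orbifold disc around it. We would then approximate the boundary of that disc by boundaries of ordinary discs, and glue the two sides to a teardrop.

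\section{Existence of Free Rational Curves}

Throughout, $n=\dim\X\geq1$, and $\X^\circ\subset\X$ is the open subscheme where the stabilizers are trivial. Degrees are measured by an ample class $L$ on $X$, with $L=-K_\X$ in the Fano case. A rational curve $f$ is free if $f^*T_\X$ is nef.

We use the twisted stable maps of \cite{AV02} and \cite{AOV11}. These are representable morphisms from nodal curves which may have cyclic stabilizers at the nodes and the markings. For given genus, degree and number of markings, they form a proper stack with projective coarse space, quasi-finite over the stack of stable maps to $X$. The first three statements below also hold in positive characteristic, provided it does not divide the orders of the stabilizers. Note that a teardrop is never constant, as $\PP(1,m)$ is simply connected.

\begin{lem}\label{leaf}
Let $C$ be a twisted curve of genus zero with at most one smooth orbifold point, and let $f:C\to\X$ be representable. If $C$ is not a scheme, then the restriction of $f$ to some component is a teardrop.
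\end{lem}
\begin{proof}
If no node is an orbifold point, take the component which contains the smooth orbifold point. Otherwise, the components and the orbifold nodes form a forest with at least one edge. It has two leaves, and one of them carries no further orbifold point.
\end{proof}

\begin{lem}\label{rigid}
Let $x\neq x'$ be points of $X$. Let $\mathcal M$ be a closed substack of the stack of two-pointed twisted stable maps of genus zero and given degree. If all members of $\mathcal M$ are irreducible and send the markings to $x$ and $x'$, then $\dim\mathcal M\leq0$.
\end{lem}
\begin{proof}
Otherwise there is a ruled surface $S\to Q$ over a complete curve, with disjoint sections $\sigma,\sigma'$, and a non-constant family of stable maps $u:S\to X$ which contracts these sections to $x$ and $x'$. From $u^*L.\sigma=u^*L.\sigma'=0$ we see that $u^*L$ is numerically a multiple of $\sigma$ and that $\sigma^2=0$. So $u(S)$ is a curve. After a base change, a general fiber of $u$ provides a third section, disjoint from the other two. Then $S=Q\times\PP^1$ and $u$ is constant along $Q$, a contradiction.
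\end{proof}

\begin{cor}\label{minimal}
Assume that $\X$ contains a teardrop, and let $d$ be the least degree of one.
\begin{enumerate}
\item A twisted stable map of genus zero and degree $d$ whose only marking is an orbifold point is irreducible.
\item The teardrops $\PP(1,m)\to\X$ of degree $d$ which send the orbifold point to a given $y\in X$ depend on at most $n+1$ parameters.
\item A teardrop $f$ of degree $d$ satisfies $-K_\X.f\leq n+1$.
\end{enumerate}
\end{cor}
\begin{proof}
In (1), some component is a teardrop by lemma~\ref{leaf}, so all others are contracted. If there were any others, an end of the tree would be contracted and would carry at most one marking. This contradicts stability.

The same argument applies if there is a second, ordinary marking which maps to a point $x\neq y$. By lemma~\ref{rigid}, there are finitely many such stable maps for each $x$. The automorphism group of the two-pointed source has dimension one, which gives (2).

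By \name{Riemann--Roch}, the deformations of $f$ which are constant on the orbifold point $\infty$ depend on at least $\chi(f^*T_\X(-\infty))\geq-K_\X.f$ parameters. Hence (3) follows from (2).
\end{proof}

If there are no teardrops, lemma~\ref{leaf} says that orbifold points cannot appear when rational curves degenerate. This is what makes the argument of \cite{Ca92} and \cite{KMM92} work for orbifolds. We follow the presentation in \cite[chap.~5]{De01}.

\begin{prop}\label{fano}
If $\X$ is Fano and contains no teardrop, then any two points of $X$ are joined by a connected chain of rational curves in $\X$.
\end{prop}
\begin{proof}
By lemma~\ref{leaf}, the unmarked twisted stable maps of genus zero and degree at most $n+1$ form a proper family of trees of rational curves. By \cite[IV.4.16]{Ko96}, there are a dense open set $X^0\subset X$ and a proper surjection $\pi:X^0\to Z^0$ whose fibers are full equivalence classes for the relation generated by this family. If $Z^0$ is a point, we are done. Otherwise, fix a fiber $Y$. Say that a curve \emph{leaves} $Y$ if it meets $Y$ and is not contained in it. We obtain a contradiction if we find a rational curve of degree at most $n+1$ which leaves $Y$.

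Spread out all data over a finitely generated ring. Curves of bounded degree form a stack of finite type, so it is enough to find such a curve over the algebraic closure of the residue field at a general closed point. For the same reason, and by corollary~\ref{minimal}(3), the reduction of $\X$ at such a point contains no teardrop. We work with this reduction from now on.

Suppose first that no rational curve at all leaves $Y$. There is a constant $b$ such that $\deg(\pi\circ f)\leq b\,(-K_\X.f)$ for all curves $f$ meeting $X^0$, where the left side refers to a projective embedding of $Z^0$. Choose a smooth projective curve $C$, a point $c\in C$ and a map $f_0:C\to\X$ which leaves $Y$ and satisfies $f_0(c)\in Y$. Composing with a power of \name{Frobenius}, we may assume that $\deg(\pi\circ f_0)>b\,n\,g(C)$. Among all $f:C\to\X$ with
\begin{equation}\label{compete}
f(c)\in Y,\qquad \pi\circ f=\pi\circ f_0,
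\end{equation}
choose one of least degree. Then $-K_\X.f>n\,g(C)$, so $f$ moves in a non-trivial family which keeps $f(c)$ fixed.

Complete the family of graphs to a family of twisted stable maps over a smooth projective curve $Q$. By lemma~\ref{leaf}, applied to the rational tails, no orbifold points occur. We obtain a birational morphism $S\to C\times Q$ and a map $u:S\to\X$. The fiber of $S\to C$ over $c$ is connected. It consists of rational curves and of the strict transform of $\{c\}\times Q$, which $u$ contracts to $f(c)$. Hence $u$ maps this fiber into $Y$. So $\pi\circ u$ is defined near this fiber and contracts it, and therefore contracts all nearby fibers of $S\to C$. It follows that the main component of every fiber of $S\to Q$ satisfies~\eqref{compete}. By minimality there are no tails, and $S=C\times Q$. Since $u$ contracts $\{c\}\times Q$, the family is trivial. This is absurd.

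So we may choose a rational curve $f$ of least degree which leaves $Y$. Mark two points on it, with images $x\in Y$ and $x'\notin Y$. Any stable map of genus zero and the same degree with markings over $x$ and $x'$ has a component which leaves $Y$. By minimality and stability, it is irreducible. These stable maps depend on at least $-K_\X.f-n-1$ parameters, so lemma~\ref{rigid} gives $-K_\X.f\leq n+1$.
\end{proof}

We shall use chain connectedness only through the following consequence. Its proof is the comb argument of \cite[II.7.9, IV.3.10]{Ko96}.

\begin{lem}\label{positive}
Assume that any two points of $X$ are joined by a connected chain of rational curves in $\X$. Then every prime divisor $D$ has positive degree on some free rational curve.
\end{lem}
\begin{proof}
By generic smoothness, there is a countable union $N$ of proper closed subsets of $X$ which contains $D$ and all non-free rational curves. Call a point good if it lies on a rational curve not contained in $N$. Points outside $N$ are good, and it suffices to find a good point on $D$. So let $f$ be a rational curve through $p$ and $p'$, with $p$ good. We show that $p'$ is good.

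Let $f_1\not\subset N$ pass through $p$, and set $b=-K_\X.f_1$. As $f_1$ is free, its deformations pass through a general point of $f$, and very general ones among these are not contained in $N$. Attach $k$ of them to $f$ at distinct points, and mark a point of $f$ over $p'$.

The deformations of this comb which keep the marking over $p'$ depend on at least $-K_\X.f+kb-2$ parameters. Those which preserve all nodes depend on at most $c+k(b-1)$ parameters, with $c$ independent of $k$. Indeed, each tooth contributes one parameter for its position and $b-2$ for a free curve through a given point. So for large $k$ there is a one-parameter deformation which smoothes a node. The component carrying the marking then specializes to a curve containing a tooth. Its very general member passes through $p'$ and is not contained in $N$.
\end{proof}

\section{Families of Chains}

In this section we assume that every prime divisor has positive degree on some free rational curve. The aim is to construct the cover which will turn out to be a manifold.

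Recall that evaluation is a smooth map on the space of free curves. Thus a general member of a component of this space avoids a given subset of codimension two, and is transversal to a given reduced divisor in $\X$.

\begin{notation}
A \emph{free chain} is a sequence of free curves $c_1,\dots,c_k$ with $c_i(\infty)=c_{i+1}(0)$ and with all $c_i(0),c_i(\infty)$ in $\X^\circ$. We view it as a map from a nodal curve, with starting point $c_1(0)$ and end point $c_k(\infty)$.

A \emph{dominating family} is a family of free chains over a smooth irreducible variety $H$, all starting at the same point $x_0$, whose end point map $\varphi:H\to X$ is dominant. Let $X_H$ be the normalization of $X$ in the algebraic closure of $\CC(X)$ in $\CC(H)$. Then $\varphi$ factors through $X_H$. We call $\deg(X_H/X)$ the \emph{index} of $H$.
\end{notation}

\begin{lem}
Dominating families exist.
\end{lem}
\begin{proof}
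We use the cutting argument of \cite[lemma~2.3]{JL26}. Free chains form countably many smooth irreducible families, and on each the starting point and the end point are smooth maps. For each family, take the closure of its image in $X\times X$. Let $R$ be one of these closures, of maximal dimension $n+l$. If $l=n$, fix a general starting point and we are done.

Suppose $l<n$, and let $\Sigma\subset X$ be the intersection of $l+1$ very general very ample divisors. In each family, the end points of the chains starting on $\Sigma$ lie in a subset of dimension at most $n-1$. The general fibers of the second projection of $R$ have dimension $l$, so that for the family defining $R$ these end points contain a dense open subset of a divisor $D$.

Take a component of the space of free curves with positive degree on $D$. Its general member meets this open subset. Appending these curves, we find that the end points of chains starting on $\Sigma$ contain a dense open subset of $X$. This is impossible for a countable union of proper subvarieties.
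\end{proof}

The next lemma is \name{Koll\'ar}'s smoothing of a comb with conjugate teeth \cite{Ko99}. Let $F\supset\CC$ be a field and $x\in\X^\circ(F)$. Let $F'=F(\tau)$ be a finite extension, and $c:C\to\X$ a free chain over $F'$ starting at $x$. Attach $C$, by its starting point, to the closed point $\Spec F'\subset\mathbb A^1_F\subset\PP^1_F$ defined by $\tau$. Map the resulting curve to $\X\times\PP^1$ by $(x,\mathrm{id})$ on $\PP^1_F$ and by $(c,\tau)$ on $C$, and mark the point $\infty\in\PP^1_F$. We call this stable map the comb of $c$. It is defined over $F$, and its geometric teeth are the conjugates of $c$.

\begin{lem}\label{comb}
There are a smooth connected $F$-curve $W$, a point $o\in W(F)$ and a family of stable maps over $W$ whose member at $o$ is the comb of $c$. Over $W\setminus o$ it is a family of graphs of free curves $f:\PP^1\to\X$ with $f(\infty)=x$.
\end{lem}
\begin{proof}
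The pull-back $E$ of $T_{\X\times\PP^1}$ to the comb is nef on every component, so $H^1(E(-\infty))=0$. Consider the stack of stable maps sending the marking to $(x,\infty)$. At the comb it is smooth over the stack of pointed nodal curves. Hence it is smooth there, and graphs of free curves are dense near the comb. By \cite[thm.~6.3]{LMB00}, the comb lifts to an $F$-point $o$ of a smooth chart. Take for $W$ a neighborhood of $o$ in a smooth curve through $o$ which is not contained in the boundary.
\end{proof}

The argument for the following proposition is adapted from \cite{Ko00}.

\begin{prop}\label{cover}
There is a connected finite \'etale cover $\X'\to\X$ which has a dominating family of index one.
\end{prop}
\begin{proof}
Choose a dominating family $H$ of least index $e$, and let $\X'$ be the normalization of $\X$ in $\CC(X_H)$. It suffices to show that $\X'\to\X$ is \'etale. Indeed, the chains then lift to $\X'$, with end points prescribed by $H\to X_H$. The lifts have a common starting point because $H$ is connected, and they form a family of index one. By purity, we only have to exclude branching over a prime divisor $D\subset\X$.

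Let $F=\CC(X)$. Over a finite extension of $F$ there is a free curve which starts at the generic point of $X$ and has positive degree on $D$. Apply lemma~\ref{comb} to it and interchange $0$ and $\infty$. The curves over $W\setminus o$ lie in a component $V$ of the space of free curves $c$ with $c(0)\in\X^\circ$, and they have positive degree on $D$. The generic fiber of $V\to X$, $c\mapsto c(0)$, is smooth and irreducible. It receives a map from $W\setminus o$, which is geometrically irreducible because $W$ has an $F$-point. So this generic fiber is geometrically irreducible as well.

It follows that $H\times_XV$ is smooth and irreducible, and that the algebraic closure of $\CC(X)$ in its function field is still $\CC(X_H)$. Consider
$$
H'=(H\times_XV)\times\mathbb A^1\longrightarrow X,\qquad (h,c,t)\longmapsto c(t).
$$
An open subset of $H'$ is a dominating family, and since $H'$ is smooth, the map factors through $X_{H'}$ on all of $H'$. Restriction to $t=0$ gives a map $X_H\to X_{H'}$ over $X$. By minimality of $e$, it is an isomorphism.

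Thus a general $c\in V$ lifts to $X_H$ through each of the $e$ points over $c(0)$: choose $h$ over that point and let $t$ vary. So the cover has trivial monodromy along $c$. But $c$ meets $D$ transversally at a general point. Hence the cover is not branched over $D$.
\end{proof}

\section{The case that there is no teardrop}

This section contains the main step.

\begin{prop}\label{smooth}
Assume that $\X$ contains no teardrop and has a dominating family $H$ of index one. Then $\X=\X^\circ$.
\end{prop}

We keep these assumptions for the whole section, and write $x_0$ for the starting point of the family.

\subsection{End points of rational curves}

A meromorphic map from a disc to $X$ need not lift to $\X$, because orbifold points may have to be inserted in the source. The following lemma will rule this out for the maps that we construct.

\begin{lem}\label{coarse}
Let $\mathcal M$ be the stack of twisted stable maps of genus zero and given degree with two ordinary markings, the first of which maps to $x_0$. Then evaluation at the second marking factors through the projective coarse space $M$ of $\mathcal M$, giving a morphism $\mathrm{ev}:M\to\X$.
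\end{lem}
\begin{proof}
By the existence of relative coarse spaces \cite[thm.~3.1]{AOV11}, it suffices to show that every automorphism of a member $f:C\to\X$ acts trivially on the image of the second marking. By lemma~\ref{leaf}, $C$ is a scheme.

Let $G$ be a cyclic group of automorphisms of $f$. At each $G$-fixed point $q\in C$ we get a homomorphism $G\to\Aut f(q)$. It is trivial at the first marking, as $x_0\in\X^\circ$. Suppose that it is non-trivial at the second. The group $G$ fixes all nodes on the path between the markings. So there is a component $C_1\cong\PP^1$ with fixed points $q,q'$ such that the homomorphism is trivial at $q$ and non-trivial at $q'$.

An element which acts trivially on $C_1$ gives an automorphism of the object $f|_{C_1}$. This is trivial at $q$, hence everywhere. Therefore $f|_{C_1}$ descends to $[C_1/\overline G]\to\X$, where $\overline G$ is a non-trivial cyclic group of rotations about $q$ and $q'$. In the relative coarse space of this map, the stabilizer at $q$ disappears and the one at $q'$ does not. We have found a teardrop.
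\end{proof}

\subsection{Approximation by boundaries of discs}

\begin{notation}
For $\frac12<r<1$ set $A=\{r\leq|z|\leq r^{-1}\}$ and $\Delta=\{|z|\geq r\}\cup\{\infty\}$. Let $P\subset\CC^n$ be a closed polydisc with center $0$. Call a map $\Theta:A\times P\to\X^\circ$ \emph{extendable} if it is holomorphic near $A\times P$ and has the following property. For every holomorphic $w:\operatorname{int}\Delta\to\operatorname{int}P$, the map $z\mapsto\Theta(z,w(z))$ extends from $\operatorname{int}A$ to a holomorphic map $\operatorname{int}\Delta\to\X$.
\end{notation}

\begin{lem}\label{runge}
There is a dense Zariski open set $U\subset\X^\circ$ with the following property. If $\theta$ is a holomorphic map from a neighborhood of $S^1\times\{0\}\subset\CC\times\CC^n$ to $U$, then for suitable $A$ and $P$ it is a uniform limit on $A\times P$ of extendable maps.
\end{lem}

\begin{proof}
\emph{Step 1: a family of combs.}
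Choose a transcendence basis $a=(a_1,\dots,a_k)$ of $F'=\CC(H)$, set $F=\CC(a)$, and apply lemma~\ref{comb} to the generic chain of the family. Near $o$, the curve $W$ is isomorphic to a neighborhood of the origin in a plane curve
$$
y=R(a,\varepsilon,y),\qquad R\in(\varepsilon,y^2)\,F[\varepsilon,y].
$$
Spread this out. We obtain a polynomial $\gamma(a)\neq0$ such that $R$ has coefficients in $\CC[a,\gamma^{-1}]$. The family of stable maps is then defined over a Zariski neighborhood $\mathcal W$ of $\{\varepsilon=y=0\}$ in the hypersurface $\{y=R\}\subset\{\gamma\neq0\}\times\CC^2$. Over $\mathcal W^*=\mathcal W\cap\{\varepsilon\neq0\}$ it consists of graphs of maps $f_{a,\varepsilon,y}:\PP^1\to\X$ sending $\infty$ to $x_0$. Marking $\infty$ and a point $t\in\CC$ gives a morphism
$$
\kappa:\mathcal W^*\times\CC\to M,\qquad \mathrm{ev}\,\kappa(a,\varepsilon,y,t)=f_{a,\varepsilon,y}(t).
$$

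Shrink $H$ so that it is affine, the $a_i$ define an \'etale map $\alpha:H\to\{\gamma\neq0\}$, and the chain $h\in H$ is a tooth of the comb over $\alpha(h)$. For $(h,\varepsilon)$ near $H\times\{0\}$, let $y(h,\varepsilon)$ be the small solution of $y=R(\alpha(h),\varepsilon,y)$.

The end point of the generic chain is a smooth point of its comb. Choose a function on the total space of the family over $W_{F'}$ which restricts to a local parameter of the comb at this point. Its zero set is \'etale over $W_{F'}$ there. After shrinking $H$ again, the inverse function theorem provides a point on the curve over $(\alpha(h),\varepsilon,y(h,\varepsilon))$ which depends holomorphically on $(h,\varepsilon)$, and which is the end point of the tooth $h$ for $\varepsilon=0$. Write its image in $\X\times\PP^1$ as $(\Phi(h,\varepsilon),t(h,\varepsilon))$. On a neighborhood of $H\times\{0\}$ in $H\times\CC$, the maps $\Phi$ and $t$ take values in $\X^\circ$ and $\CC$, and
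\begin{equation}\label{tooth}
\Phi(h,0)=\varphi(h),\qquad
\Phi(h,\varepsilon)=\mathrm{ev}\,\kappa\bigl(\alpha(h),\varepsilon,y(h,\varepsilon),t(h,\varepsilon)\bigr)\quad(\varepsilon\neq0).
\end{equation}

Since $H$ has index one, the general fiber of $\varphi$ is connected. Choose $U$ so that over $U$ the map $\varphi$ is smooth and is a topological fiber bundle with connected fibers \cite[cor.~5.1]{Ve76}.

\emph{Step 2: lifting $\theta$.}
We may assume that the domain $\Omega$ of $\theta$ is Stein. The pull-back of $H$ under $\theta$ is a closed submanifold of some $\Omega\times\CC^N$, submersive over $\Omega$. It is therefore a holomorphic retract, over $\Omega$, of a neighborhood \cite[sect.~3.3]{Fo17}. As the fibers are connected, it has a continuous section over $S^1\times\{0\}$. Approximate this section by a Laurent polynomial in $z$ and apply the retraction. We obtain a holomorphic map $h_0$ to $H$ with $\varphi\circ h_0=\theta$, defined near some $A\times P$. The sets $A$ and $P$ stay fixed from now on.

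\emph{Step 3: three approximations.}
First, approximate $\alpha\circ h_0$ near $A\times P$ by a map $a(z,w)$ with components in $\CC[z,z^{-1},w]$. Since $\alpha$ is \'etale, $a=\alpha\circ h$ for a holomorphic map $h$ close to $h_0$.

Secondly, choose $j$ and then $j'$ so large that $q=z^{-j'}\gamma(a(z,w))^j$ and all coefficients of $q\,R(a(z,w),\varepsilon,y)$ lie in $\CC[z^{-1},w]$. Note that $q$ has no zero on $A\times P$. The substitution $\varepsilon=\delta q^2$, $y=qy'$ turns the equation $y=R$ into
$$
y'=R',\qquad R'\in(\delta,y'^2)\,\CC[z^{-1},w,\delta,y'].
$$
For a small constant $\delta$, this has a solution $y'=O(\delta)$ which is holomorphic near the whole compact set $\Delta\times P$. So $\varepsilon(z,w)=\delta q^2$ and $y(z,w)=qy'$ are holomorphic near $\Delta\times P$. On $A\times P$ we have $y(z,w)=y(h(z,w),\varepsilon(z,w))$, by uniqueness of the small solution. Fix $\delta\neq0$ so small that $\Phi(h,\varepsilon)$ is close to $\varphi\circ h$ on $A\times P$.

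Thirdly, approximate $t(h(z,w),\varepsilon(z,w))$ on $A\times P$ by $t_1\in\CC[z,z^{-1},w]$, and set
$$
\Theta=\mathrm{ev}\circ\kappa\circ(a,\varepsilon,y,t_1).
$$
By~\eqref{tooth}, if the three choices are made in this order, $\Theta$ is as close to $\theta$ as we like.

\emph{Step 4: extension.}
Let $w:\operatorname{int}\Delta\to\operatorname{int}P$ be holomorphic. Along its graph, $a,\varepsilon,y,t_1$ are meromorphic functions on $\operatorname{int}\Delta$. Over $\operatorname{int}A$ they take values in the domain of the algebraic map $\kappa$. Composing with $\kappa$, we get a meromorphic map from the disc $\operatorname{int}\Delta$ to the projective scheme $M$. Such a map is holomorphic. By lemma~\ref{coarse}, we may compose it with $\mathrm{ev}:M\to\X$. So $\Theta$ is extendable.
\end{proof}

\subsection{Gluing}

The last step is a splitting of \name{Cartan} type, as in \cite[chap.~5]{Fo17}. On an annulus it can be done directly.

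\begin{proof}[Proof of proposition~\ref{smooth}]
Suppose that some stabilizer contains an element $g$ of order $m\geq2$. Choose an analytic orbifold chart in which $g$ is diagonal, with eigenvalues $e^{2\pi i a_j/m}$ and $0\leq a_j<m$. For $0<|z|<2$ and small $v\in\CC^n$, let $\theta(z,v)\in X$ be the image of the point
$$
(s^{a_1}v_1,\dots,s^{a_n}v_n),\qquad s^m=z.
$$
This does not depend on the choice of $s$. Wherever $\theta$ takes values in $\X^\circ$, it is locally biholomorphic in $v$. The set of $(z,v)$ with $|z|=1$ and $\theta(z,v)\notin U$ has real dimension at most $2n-1$. So there is a small $v^0$ with $\theta(S^1\times\{v^0\})\subset U$.

Apply lemma~\ref{runge} to $\theta(z,v^0+w)$. With $A$ and $P$ fixed, we obtain extendable maps
$$
\Theta(z,w)=\theta\bigl(z,v^0+w+\eta(z,w)\bigr),
$$
where $\eta$ is holomorphic and arbitrarily small on $A\times P$.

The Laurent expansion splits a bounded holomorphic map $u:\operatorname{int}A\to\CC^n$ as $u_++u_-$. Here $u_+$ extends to $\{|z|<r^{-1}\}$, while $u_-$ extends to $\operatorname{int}\Delta$ and vanishes at $\infty$. Both projections are bounded in the supremum norm. For small $\eta$, the \name{Cauchy} estimates show that
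$$
w\longmapsto-\bigl(\eta(z,w(z))\bigr)_-
$$
is a contraction of the space of holomorphic maps $\operatorname{int}\Delta\to\frac12P$. Let $w$ be its fixed point. Then
$$
v=v^0+w+\eta(z,w)=v^0+\bigl(\eta(z,w)\bigr)_+
$$
extends to $\{|z|<r^{-1}\}$ and stays close to $v^0$.

The map $s\mapsto(s^{a_j}v_j(s^m))_j$ is equivariant for an isomorphism $\mu_m\cong\langle g\rangle$. It defines a representable map to $\X$ from the disc $\{|z|<r^{-1}\}$ with one orbifold point, of order $m$, at the origin. On $\operatorname{int}A$ this map takes values in $\X^\circ$ and equals $\Theta(z,w(z))$, which extends to the ordinary disc $\operatorname{int}\Delta$. Together they give a representable holomorphic map $\PP(1,m)\to\X$. It is algebraic, since the coarse map $\PP^1\to X$ is algebraic and meets $\X^\circ$. This is a teardrop, a contradiction.
\end{proof}

\section{The case that there is a teardrop}

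We now sweep out $\X$ by teardrops of least degree. This is the method of \name{Mori}, in the form given to it by \name{Li} and \name{Zhou} \cite{LZ25} for ample tangent bundles. In particular, the map $\nu$ below appears there. At an isolated orbifold point nefness is enough, because no summand of the tangent bundle along a teardrop can have degree zero.

\begin{prop}\label{weighted}
Let $n\geq2$. Assume that only finitely many points of $\X$ have non-trivial stabilizer, that all rational curves are free, and that $\X$ contains a teardrop. Then there is a finite \'etale morphism $\PP(a_1,\dots,a_n,m)\to\X$.
\end{prop}

\begin{notation}
Let $f_0:\PP(1,m)\to\X$ be a teardrop of least degree. Use coordinates $(s:t)$ of weights $1$ and $m$, so that $\infty=(0:1)$ is the orbifold point, and set $y=f_0(\infty)$. Choose a chart at $y$ in which $\mu_m$ acts diagonally. As $y$ is an isolated orbifold point, the weights can be chosen with $0<a_i<m$.

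Consider the teardrops $f:\PP(1,m)\to\X$ together with an isomorphism between the restrictions of $f$ and $f_0$ to $\{s=0\}$. They form an algebraic space \cite{Ol06}. Let $\mathcal H$ be the connected component of $f_0$. Near $\infty$, each $f\in\mathcal H$ has a distinguished lift $(s^{a_i}v_i(s^m))_i$ to the chart. Define
$$
\nu:\mathcal H\to\CC^n,\qquad \nu(f)=(v_1(0),\dots,v_n(0)).
$$
The group $B=\Gm\ltimes\Ga$ of substitutions $(s,t)\mapsto(\lambda s,t+\mu s^m)$ acts on $\mathcal H$. The map $\nu$ is $\Ga$-invariant, and $\Gm$-equivariant with weights $a_1,\dots,a_n$.
\end{notation}

\begin{lem}\label{param}
There is a function $\tau$ of weight $m$ on $\mathcal H$, on which $\Ga$ acts by $\tau\mapsto\tau+\mu$, such that $(\nu,\tau)$ is an isomorphism $\mathcal H\to(\CC^n\setminus0)\times\CC$. Evaluation at $(1:0)$ is a smooth map $\mathcal H\to\X$.
\end{lem}
\begin{proof}
Let $f\in\mathcal H$. By \cite{MT16}, $f^*T_\X\cong\bigoplus\OO(b_i)$. Composing $f$ with a finite map $\PP^1\to\PP(1,m)$ shows that $b_i\geq0$. So the push-forward $E=\bigoplus\OO(\lfloor b_i/m\rfloor)$ of $f^*T_\X$ to the coarse line is globally generated.

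Near $\infty$, the sections of $E$ are the vectors $(s^{a_i}u_i(s^m))_i$, and $u(0)$ identifies the fiber $E_\infty$ with $\CC^n$. As sections of $f^*T_\X$, they all vanish at $s=0$. Hence $\mathcal H$ is smooth with tangent space $H^0(E)$, and $d\nu$ is the evaluation $H^0(E)\to E_\infty$. It follows that both $\nu$ and evaluation at $(1:0)$ are smooth.

By corollary~\ref{minimal}(2), $\deg E\leq1$. The generator of the $\Gm$-action gives a non-zero section of $E$ which vanishes at $(1:0)$. So $E\cong\OO(1)\oplus\OO^{n-1}$, and this section has no other zero. Its value at $\infty$ is $(a_i\nu_i(f))_i$. Thus $\nu(f)\neq0$, and $\dim\mathcal H=n+1$.

By corollary~\ref{minimal}(1), the unparametrized teardrops of least degree form a proper stack. The quotient $[\mathcal H/B]$ is proper over it, since it only adds a trivialization of the marked gerbe and an isomorphism at that point. So $\nu$ induces a proper \'etale map $[\mathcal H/B]\to\PP(a_1,\dots,a_n)$. The group $\Ga$ has finite stabilizers and therefore acts freely. By base change, $\mathcal H/\Ga\to\CC^n\setminus0$ is finite and \'etale. As $n\geq2$, it is an isomorphism.

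We have shown that $\mathcal H$ is a $\Gm$-equivariant $\Ga$-torsor over $\CC^n\setminus0$. The obstruction to the existence of $\tau$ lies in $H^1(\PP(a_1,\dots,a_n),\OO(m))$, which is zero because $m>0$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{weighted}]
Set $Z=\PP(a_1,\dots,a_n,m)$ and $p=(0:\dots:0:1)$. By lemma~\ref{param}, $[\mathcal H/\Gm]=Z\setminus p$. Evaluation at the $\Gm$-fixed point $(1:0)$ gives a map $e:Z\setminus p\to\X$, which is smooth and therefore \'etale.

We extend $e$ over $p$, using the chart $\tau=1$. Write $f_{\nu,\tau}$ for the teardrop with coordinates $(\nu,\tau)$. A small $\nu\neq0$ has the form $(\lambda^{a_i}\nu'_i)_i$ with $\nu'$ on the unit sphere and $\lambda$ small. Then
$$
e(\nu)=f_{\nu,1}(1:0)=f_{\nu',0}(\lambda:1).
$$
By compactness of the sphere, $e(\nu)\to y$ as $\nu\to0$. A small punctured ball is simply connected, so on it $e$ lifts to the chart at $y$. By \name{Hartogs}' theorem the lift extends over the origin. Its Jacobian cannot have an isolated zero. So $e$ extends to an \'etale map $Z\to\X$, which is algebraic as both stacks are proper.

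Since $\mu_m$ acts faithfully on the chart at $y$, we have $\gcd(a_1,\dots,a_n,m)=1$. Thus the stabilizers of $Z$ act faithfully on the tangent spaces, and the \'etale map $e$ is injective on them. So $e$ is representable, proper and \'etale, hence finite.
\end{proof}

\section{Proof of theorems~\ref{mainthm} and~\ref{cpthm}}

\begin{proof}[Proof of theorem~\ref{mainthm}]
We saw in the introduction that the two cases exclude each other. Assume that $\X$ contains no teardrop. By hypothesis or by proposition~\ref{fano}, any two points are joined by a chain of rational curves. By lemma~\ref{positive} and proposition~\ref{cover}, some finite \'etale cover $\X'$ has a dominating family of index one. A teardrop in $\X'$ would give one in $\X$. So $\X'$ is a projective manifold, by proposition~\ref{smooth}. Let $Z$ be the Galois closure of $\X'\to\X$ and $\Gamma$ its group. Then $Z$ is a projective manifold and $\X\cong[Z/\Gamma]$.
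\end{proof}

\begin{proof}[Proof of theorem~\ref{cpthm}]
Ampleness of $-K$ and nefness of the tangent bundle are invariant under finite \'etale covers. Weighted projective spaces have nef tangent bundle by the \name{Euler} sequence. So the condition is sufficient.

Conversely, let $T_\X$ be nef. There are two cases.
\begin{description}
\item[No teardrop] By theorem~\ref{mainthm}, $\X\cong[Z/\Gamma]$ with $Z$ a manifold. This manifold is Fano and has nef tangent bundle.
\item[A teardrop] By proposition~\ref{weighted}, a weighted projective space $Z$ is a finite \'etale cover of $\X$. It is simply connected, so the cover is Galois. Its weights are pairwise coprime, because it has only finitely many orbifold points.\qedhere
\end{description}
\end{proof}

Finally, we show that the hypothesis on the orbifold points cannot be dropped from theorem~\ref{cpthm}.

\begin{example}\label{conic}
Let $\X$ be the root stack of odd order $m\geq3$ of $\PP^2$ along a smooth conic, and let $D\subset\X$ be the root divisor. Then $\X$ is Fano, and $SO_3$ acts transitively on $\X\setminus D$. On a curve not contained in $D$, the bundle $T_\X$ is generically generated by global sections. On $D$ it is an extension of two ample line bundles. So $T_\X$ is nef.

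The complement of the conic has fundamental group $\mathbb Z/2$, generated by a meridian. As $m$ is odd, $\X$ is simply connected. It is not a manifold. Nor is it a weighted projective space, because no two-dimensional torus preserves the conic.
\end{example}

\end{document}
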